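# Determination of convex bodies among measurable sets from finitely many X-rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a finite set of directions whose X-rays distinguish every convex body from every other measurable set, and even from every other density with values in $[0,1]$. The directions do not depend on the body, and no bound on its size, smoothness or eccentricity is assumed. The proof combines the sign principle of the Markov–Krein moment problem with a stability result for functions that are almost invariant under the chord maps of a convex curve. As a consequence, a convex body can be reconstructed consistently from noisy moments of these X-rays by convex quadratic programming.

## 1. Introduction

The basic measurement in tomography is the *X-ray*
$$X_u\phi(x)=\int_{\mathbb R}\phi(x+tu)\,dt,\qquad x\in u^\perp,$$
of a density $\phi$ in a direction $u$. Hammer (1963) asked how many X-rays are needed to determine a convex body.

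Giering (1962) showed that three directions, chosen according to the body, distinguish a planar convex body from all other convex bodies. Gardner and McMullen (1980) proved that certain fixed sets of four directions distinguish any two convex bodies, and that three never do. Gardner and Gritzmann (1997) found lattice directions with this property, and Gardner and Kiderlen (2007) gave a consistent reconstruction algorithm. In all these results the competing set is assumed to be convex.

Uniqueness among all measurable sets was characterized for two directions by Lorentz (1949). It was studied further by Fishburn et al. (1990), Kemperman (1990) and Gardner (1992b), who identified classes of sets of uniqueness. Gardner (1992a) showed that a convex polygon is determined among measurable sets by three X-rays adapted to it. This leaves the question, see Gardner (2006, Chapter 2), whether one finite set of directions works for all convex bodies. We answer it affirmatively.

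**Theorem 1.1.** *There is a finite set $U\subset S^1$ with the following property. If $K\subset\mathbb R^2$ is a convex body, $\phi:\mathbb R^2\to[0,1]$ is measurable, and $X_u\phi=X_u\mathbf 1_K$ almost everywhere for all $u\in U$, then $\phi=\mathbf 1_K$ almost everywhere. The same directions, placed in a two-dimensional subspace, have this property in $\mathbb R^d$ for every $d\ge2$.*

Our set $U$ is chosen at random and has about $4\cdot10^8$ elements. We make no attempt to reduce this number.

The starting point is the work of Kousholt and Schulte (2016) on geometric moments. They use that a body is determined by linear measurements if some measured function has the sign pattern of the body. They treat general bodies by approximation and a stability result for functions. We follow this plan with ridge functions in place of polynomials. Interpolating a convex ridge function along horizontal chords gives a test function with the required sign. The interpolant is not measured, but its contribution is described by a function $\Phi$ of one variable that is almost invariant under the chord maps of the body. The main work is a stability result for such functions, Theorem 5.1.

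Several tools are borrowed. The linear equations in Lemma 4.2 are of the kind that underlies the argument of Gardner and McMullen, and we solve them by Leont'ev's device of dividing out zeros and by the method of Hörmander (1967). In the proof of Theorem 5.1, Step 1 is Borel's growth lemma, Step 5 is in the spirit of Duminy's theorem (see Navas, 2011), and Step 7 adapts the bounded flows of Laczkovich (1990) and Marks and Unger (2017).

Section 2 fixes the notation. Section 3 derives the consequences of the sign principle, and Section 4 selects the directions. The stability result and Theorem 1.1 are proved in Section 5. Section 6 treats least squares estimators.

## 2. Notation and preliminaries

A convex body is a compact convex set with nonempty interior. We put $J_t=[-t,t]$ and write $\operatorname{Var}(f;J)$ for the variation of $f$ on $J$. For a bounded measurable function $\Phi$ and an interval $J$, let
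$$\omega(J)=\min_{c\in\mathbb R}\ \sup_{I\subset J}\Big|\int_I(\Phi-c)\Big|,$$
where $I$ runs through intervals. Taking for $c$ the mean of $\Phi$ on $J$ loses at most a factor $2$. If $|\int_I\Phi|\le B$ for all $I\subset J$, integration by parts gives
$$\Big|\int_I\Phi f\Big|\le B\big(\sup|f|+\operatorname{Var}(f;J)\big).\tag{2.1}$$

Numbers $a_1,\dots,a_m\in(1,2)$ will be fixed in Section 4. We set
$$\mathcal A^+=\{1,2,3,a_1,\dots,a_m\},\qquad\mathcal A=\mathcal A^+\cup\{0,-1\},\qquad \ell_a(x,y)=y-ax.$$
The positive constants $C,c$ and the constants in $O(\cdot)$ depend only on $\mathcal A$. The parameter $\eta>0$ is sufficiently small in terms of $\mathcal A$, and $o(1)$ tends to $0$ with $\eta$, uniformly in everything else.

Let $L(y)=(x_L(y),y)$ and $R(y)=(x_R(y),y)$ be the left and right endpoints of the horizontal chord of $K$ at height $y$. We call $K$ *flat* if these are defined on $J_{1000}$ and
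$$x_L(0)=0,\qquad x_R(0)=1,\qquad |x_L'|,|x_R'|\le\eta\ \text{ on }J_{1000}.$$
By convexity, $K$ then lies in $\{|x|\le1+\eta|y|\}$. The *chord map* $S_a$ is defined on $J_{900}$ by $\ell_a(R(S_ay))=\ell_a(L(y))$, that is,
$$S_ay-y=a\big(x_R(S_ay)-x_L(y)\big).\tag{2.2}$$
We have $S_ay=y+a+O(\eta)$ and $S_a'=1+O(\eta)$. For $a>0$ the map $S_a$ is concave, because $\ell_a\circ R$ is convex, $\ell_a\circ L$ is concave, and both are increasing.

## 3. Uniqueness results

### 3.1 The sign principle

Let $0\le\phi\le1$. If $F\ge0$ on $K$ and $F\le0$ outside $K$, then
$$\int F\,(\mathbf 1_K-\phi)=\int|F|\,|\mathbf 1_K-\phi|.$$
This identity is the source of uniqueness in the $L$-moment problem (Krein and Nudelman, 1977).

Let $K$ be flat. A *ghost* is a bounded, compactly supported function $g$ such that $0\le g\le1$ on $K$, $g\le0$ outside $K$, and the X-rays of $g$ vanish in the directions $(1,a)$, $a\in\mathcal A$. A ghost vanishes at heights not met by $K$. Define
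$$\Phi(y)=\int_{-\infty}^y\frac{\int x\,g(x,s)\,dx}{x_R(s)-x_L(s)}\,ds .$$
The integrand is bounded, since $\int g(x,s)\,dx=0$ implies $\int|g(x,s)|\,dx\le2(x_R(s)-x_L(s))$.

Fix $a\in\mathcal A\setminus\{0\}$ and put $f_t=(t-\ell_a)_+$. Let $\tilde f_t$ be affine on each horizontal line and equal to $f_t$ at $L(y)$ and $R(y)$. By convexity, $\tilde f_t-f_t$ is nonnegative on $K$ and nonpositive outside. Since $\int f_tg=0$, the sign principle gives
$$\Sigma_a(t):=\int|\tilde f_t-f_t|\,|g|=\int\tilde f_t\,g=\int\big(f_t(R(y))-f_t(L(y))\big)\,d\Phi(y).\tag{3.1}$$

Let $z\notin\partial K$ have height $y$. The function $t\mapsto|\tilde f_t(z)-f_t(z)|$ is a *tent*: it is piecewise linear with knots $\ell_a(z),\ell_a(L(y)),\ell_a(R(y))$, positive and concave between the extreme knots, and zero elsewhere.

For $y\in J_{900}$, put $\sigma_a(y)=\Sigma_a(\ell_a(L(y)))$. From (3.1),
$$\Sigma_a'(\ell_a(L(y)))=\Phi(S_ay)-\Phi(y),\qquad\sigma_a(y)=\int_{-\infty}^{S_ay}\Phi\,d(\ell_a\circ R)-\int_{-\infty}^{y}\Phi\,d(\ell_a\circ L).\tag{3.2}$$
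For any constant $c_0$, let $H(y)=\int_0^y(\Phi-c_0)$ and $M(t)=\max_{J_t}|H|$. Put $W=\int_{-\infty}^0\Phi\,d(x_R-x_L)-c_0$. By (3.2), (2.2) and (2.1),
$$0\le\sigma_a(y)=H(S_ay)-H(y)-aW+O(\eta M(t))\qquad\text{if } y,S_ay\in J_t,\ t\le900.\tag{3.3}$$

### 3.2 Consequences for flat convex bodies

**Lemma 3.1.** *For $a\in\mathcal A^+$,*
$$\int_{J_{200}}|\Phi\circ S_a-\Phi|\le C\int_{J_{250}}(\sigma_a+\sigma_{-1})\le C\eta\,\omega(J_{300}).$$

*Proof.* Let $T=\ell_a(L(J_{200}))$. A tent whose support meets $T$ has support of length at least $1/2$. Indeed, for $|y|\le300$ the knots $\ell_a(L(y))$ and $\ell_a(R(y))$ are that far apart, and for $|y|>300$ they have distance at least $1$ from $T$. By concavity, the variation of such a tent on $T$ is at most $16$ times its integral over the $1$-neighbourhood of $T$. Integrating against $|g|$ and using (3.2) gives the first inequality.

Choose $c_0$ optimal for $J_{300}$. Fix a smooth $\chi\ge0$ which equals $1$ on $J_{260}$ and is supported in $J_{270}$, and put
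$$\chi_1(y)=\int_0^1\chi(y+s)\,ds,\qquad\chi_2(y)=\frac1a\int_0^a\chi(y-s)\,ds.$$
Insert (3.3) in $\int(a^{-1}\chi_1\sigma_a+\chi_2\sigma_{-1})$. The terms with $W$ cancel. By substitution, replacing $S_ay$ by $y+a$ and $S_{-1}y$ by $y-1$ costs $O(\eta M(300))$. The remaining terms then cancel by Fubini's theorem. ∎

**Lemma 3.2.** *We have $\omega(J_{300})\le C\omega(J_2)$.*

*Proof.* Choose $c_0$ optimal for $J_2$. Taking $y=0$ and $a=\pm1$ in (3.3) gives $|W|\le CM(2)$. For $2\le y\le t$, the same inequalities give
$$H(S_1^{-1}y)+W-C\eta M(t)\le H(y)\le H(S_{-1}y)+W+C\eta M(t).$$
For $-t\le y\le-2$ they bound $H(y)$ from below by means of $H(S_{-1}^{-1}y)$ and from above by means of $H(S_1y)$. Hence $M(t)\le M(t-\frac12)+CM(2)+C\eta M(t)$, and we iterate. ∎

**Lemma 3.3.** *If $\sigma_1=\sigma_{-1}=0$ on $J_{200}$, then $g=0$ almost everywhere.*

*Proof.* By positivity of the tents, $g$ vanishes on $\{|y|\le10\}$. For $a=\pm1$ it also vanishes on $\{y>10,\ \ell_a<0\}$ and on $\{y<-10,\ \ell_a>0\}$. So the X-rays of $g\mathbf 1_{\{y>0\}}$ vanish for the slopes $0,\pm1$, and (3.1) applies to this function with $a=\pm1$.

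Replace $g$ by this upper part and suppose that it is nonzero. Let $y^*$ be the lowest height of its support, so that $\Phi=0$ below $y^*$. For $y\ge0$, the functions $1-x_R'$ and $1+x_L'$ are at least $1/2$ and nondecreasing. If $y$ is slightly larger than $y^*$, then
$$\ell_1(L(s))>\ell_1(R(y))\quad\text{and}\quad\ell_{-1}(R(s))>\ell_{-1}(L(y))\qquad\text{for all } s\ge y^*.$$
Thus (3.1) gives
$$\int_{y^*}^y\Phi\,(1-x_R')=\Sigma_1(\ell_1(R(y)))\ge0,\qquad\int_{y^*}^y\Phi\,(1+x_L')=-\Sigma_{-1}(\ell_{-1}(L(y)))\le0.$$
The reciprocals of the two weights are positive and nonincreasing. Integration by parts therefore shows that $\int_{y^*}^y\Phi$ is both nonnegative and nonpositive. Hence $\Phi(y)=0$ and $\Sigma_1(\ell_1(R(y)))=0$ for all $y$ slightly above $y^*$. Then $g$ vanishes at these heights, a contradiction. The lower part is treated symmetrically. ∎

## 4. Choice of the directions

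We write $D=d/d\xi$. If $F(\zeta)=\int e^{\zeta s}d\nu(s)$, then $F(D)f(\xi)=\int f(\xi+s)\,d\nu(s)$.

Consider quadruples $\theta=(\Pi,Z,Z_R,Z_L)$, where $\Pi$ is a real monic quartic and $Z,Z_R,Z_L$ are real functions annihilated by $\Pi(D)$. Coefficients and initial values identify $\theta$ with a point of $\mathbb R^{16}$. Let $\Theta$ be a closed ball around $\theta_0=(\zeta^4,\xi+3,1,0)$. We take it so small that, for $\theta\in\Theta$, the function
$$\rho\mapsto\frac{Z(\rho)-Z(0)}{Z_R(\rho)-Z_L(0)}$$
has derivative in $[\frac12,2]$ on $[0,3]$ and attains all values in $[1,2]$. Its inverse $\rho_\theta(a)$ is Lipschitz in $\theta$. Put
$$r(a,\rho,\zeta)=(e^{\zeta\rho}-1,\ ae^{\zeta\rho},\ a),\qquad\delta=10^{-6},\qquad m=2\cdot10^8.$$

**Lemma 4.1.** *For almost every $(a_1,\dots,a_m)\in[1,2]^m$ there is a $T_0$ such that*
$$\max_j|r(a_j,\rho_\theta(a_j),\zeta)\,v|\ge|\zeta|^{-\delta}$$
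*for all $\theta\in\Theta$, all unit vectors $v\in\mathbb C^3$, and all $\zeta$ with $|\operatorname{Re}\zeta|\le5$ and $|\zeta|\ge T_0$.*

*Proof.* The constants in this proof are absolute. Fix $\theta,v,\zeta$ with $T\le|\zeta|\le2T$, where $T$ is large, and put $t=T^{-\delta}$. Write $rv=pz-q$ with $p=v_1+av_2$, $q=v_1-av_3$ and $z=e^{\zeta\rho_\theta(a)}$. We claim that $\{a:|pz-q|\le2t\}$ has measure at most $Ct^{1/3}$.

Where in addition $|p|\le t^{1/3}$, we have $|(p,q)|\le Ct^{1/3}$. This holds on a set of measure at most $Ct^{1/3}$, since $|v|=1$. Elsewhere $|z-q/p|\le2t^{2/3}$ and $|(q/p)'|\le Ct^{-2/3}$. On an interval of length $1/(10T)$, the quotient $q/p$ then varies by at most $Ct^{2/3}$, whereas $|z(a)-z(a')|\ge cT|a-a'|$. So the exceptional proportion is at most $Ct^{2/3}$, which proves the claim.

A $T^{-2}$-net for $(\theta,v,\zeta)$ has at most $CT^{50}$ points. The assertion thus fails for some $T\le|\zeta|\le2T$ with probability at most $CT^{50}(CT^{-\delta/3})^m$. This is summable over dyadic $T$, and the Borel–Cantelli lemma applies. ∎

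We fix distinct irrational numbers $a_1,\dots,a_m$ as in Lemma 4.1.

Let $K$ be flat. A *chart of precision $\epsilon$ on $J_t$* is a Lipschitz function $\xi$ on $J_t$ with $\xi(0)=0$ and $\frac12\le\xi'\le2$, together with numbers $\rho_a$, $a\in\mathcal A^+$, such that $\rho_1=1$ and
$$|\xi(S_ay)-\xi(y)-\rho_a|\le\epsilon\qquad\text{whenever }y,S_ay\in J_t.$$
The identity is a chart of precision $O(\eta)$. The next lemma shows that every good chart has Diophantine shifts and is close to a smooth one.

**Lemma 4.2.** *Let $100\le t\le102$, and let $\xi$ be a chart of precision $\epsilon=O(\eta)$ on $J_t$. After changing the numbers $\rho_{a_j}$ by $O(\epsilon)$, the following holds.*

(i) *$\max_a|e^{2\pi ik\rho_a}-1|\ge c|k|^{-\delta}$ for all integers $k\ne0$.*

(ii) *There is a smooth coordinate $u$ on $J_{200}$ with $\|u-\mathrm{id}\|_{C^2}=o(1)$ in which*
$$S_a=u+\rho_a+O(\epsilon^{1/7}),\qquad S_a'=1+O(\epsilon^{1/14}),\qquad\operatorname{Var}(\log S_a';I)\le C(|I|+\epsilon^{1/14}),$$
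*as long as the points considered and their images lie in $J_{t-\epsilon^{1/15}}$.*

*Proof.* Any limit of such charts as $\eta\to0$ has constant increments under translation by $1$ and by the irrational number $a_1$. Hence $\xi(y)=y+o(1)$ and $\rho_a=a+o(1)$.

Put $Y=\xi^{-1}$, $X_R=x_R\circ Y$ and $X_L=x_L\circ Y$. By (2.2),
$$r(a,\rho_a,D)\,(Y,-X_R,X_L)^\top=O(\epsilon),\qquad a\in\mathcal A^+.\tag{4.1}$$
Let $\Delta$ be a $3\times3$ minor of the matrix with rows $r(a,\rho_a,\zeta)$. By Cramer's rule, $\Delta(D)$ maps each of $Y,X_R,X_L$ to a function that is $O(\epsilon)$ on $J_{70}$. With $z_a=e^{\zeta\rho_a}$, the minor of the rows $a=1,2,3$ is
$$\Delta_0=z_1-4z_2+3z_3+3z_1z_2-4z_1z_3+z_2z_3.$$
It tends to $e^\zeta(e^\zeta-1)^4$ as $\eta\to0$.

*The shifts.* By Rouché's theorem, $\Delta_0=\Pi E$, where $\Pi$ is a real monic quartic tending to $\zeta^4$ and $|E|\ge c$ on the unit disc. Dividing out the four zeros one at a time shows that $E$ is the transform of a uniformly bounded function supported in $[0,6]$. Moreover, $E(0)\to1$ and $E'(0)\to3$.

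The functions $E(D)Y$, $E(D)X_R$ and $E(D)X_L$ solve $\Pi(D)f=O(\epsilon)$. So on $J_{60}$ they are within $O(\epsilon)$ of exact solutions $Z,Z_R,Z_L$. The quadruple $\theta=(\Pi,Z,Z_R,Z_L)$ tends to $\theta_0$ and therefore lies in $\Theta$. Applying $E(D)$ to (4.1) and evaluating at $0$ gives $\rho_{a_j}=\rho_\theta(a_j)+O(\epsilon)$. We replace $\rho_{a_j}$ by $\rho_\theta(a_j)$, which preserves (4.1). Then
$$\max_a|r(a,\rho_a,\zeta)v|\ge c|\zeta|^{-\delta}|v|\qquad(|\operatorname{Re}\zeta|\le5,\ |\zeta|\ge1).\tag{4.2}$$

For $|\zeta|\ge T_0$ this is Lemma 4.1. For bounded $\zeta$ it suffices, by compactness, to check that the matrix with $\rho_a=a$ has rank $3$. This is clear if $e^\zeta\ne1$. If $e^\zeta=1$, a kernel vector satisfies $v_3=-v_2$ and $(z_{a_j}-1)(v_1+a_jv_2)=0$ for all $j$, so it is zero. Taking $v=(1,0,0)$ in (4.2) proves (i).

*Division.* Let $f_0=\Delta_0$ and $f_1=E$, and let $f_2,f_3,\dots$ be the other minors. All of them are $O(e^{7|\operatorname{Re}\zeta|})$. By (4.2) and the Cauchy–Binet formula,
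$$|f|:=\Big(\sum|f_j|^2\Big)^{1/2}\ge c(1+|\zeta|)^{-1}\qquad\text{for }|\operatorname{Re}\zeta|\le5.$$
For $|\operatorname{Re}\zeta|\ge4$ one term of $\Delta_0$ dominates, so $|f_0|\ge ce^{-|\operatorname{Re}\zeta|}$.

Let $\chi$ be a smooth function of $\operatorname{Re}\zeta$ which equals $1$ on $[-4,4]$ and is supported in $[-5,5]$. Put $\varphi_j=\chi\bar f_j/|f|^2$, and add $(1-\chi)/f_0$ to $\varphi_0$. Then $\sum f_j\varphi_j=1$. The functions $b_{jk}=\varphi_k\bar\partial\varphi_j-\varphi_j\bar\partial\varphi_k$ are supported in $|\operatorname{Re}\zeta|\le5$ and are $O((1+|\zeta|)^3)$.

Let $u_{jk}$ be $(\zeta-6)^5$ times the Cauchy transform of $b_{jk}(\zeta-6)^{-5}$. Then $\bar\partial u_{jk}=b_{jk}$ and $u_{jk}=-u_{kj}$. Hence the functions $g_j=\varphi_j-\sum_ku_{jk}f_k$ are entire and satisfy
$$\sum f_jg_j=1,\qquad|g_j|\le C(1+|\zeta|)^5e^{7|\operatorname{Re}\zeta|}.$$

Let $\psi_h$ be a standard mollifier of width $h$. By the Paley–Wiener theorem, $g_j(D)\psi_h$ is supported in $J_8$ and is $O(h^{-6})$. Apply the identity $\sum f_jg_j=1$ to $\psi_h*Y$. The term $j=1$ is within $O(h^{-6}\epsilon)$ of a function annihilated by $\Pi(D)$, and all other terms are $O(h^{-6}\epsilon)$. Since $Y$ is Lipschitz, the choice $h=\epsilon^{1/7}$ gives
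$$Y=Z^*+O(\epsilon^{1/7})\quad\text{on }J_{40},\qquad\text{with }Z^*\text{ real and }\Pi(D)Z^*=0.$$

*Extension.* Cramer's rule for $\Delta_0(D)Y(\xi)$ involves only points between $\xi+\rho_1$ and $\xi+\rho_2+\rho_3$. The two extreme terms of $\Delta_0$ have coefficient $1$, and $\Delta_0(D)Z^*=0$. By recursion, the estimate for $Y-Z^*$ extends to the whole domain of $Y$, up to distance $O(\epsilon)$ from its ends.

The solutions of $\Pi(D)f=0$ form a four-dimensional space which converges to the cubic polynomials. Hence $Z^*$ is $C^2$-close to the identity on bounded intervals. Put $u=(Z^*)^{-1}$. The first estimate in (ii) follows.

Finally, $S_a$ is concave in $y$, so in the coordinate $u$ the function $\log S_a'-Cu$ is nonincreasing. Comparing $S_a'$ with difference quotients of step $\epsilon^{1/14}$ gives the second estimate. The same monotonicity then gives the third. ∎

## 5. Stability results

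### 5.1 Stability results for functions on an interval

**Theorem 5.1.** *Let $K$ be flat and let $\Phi$ be bounded and measurable on $J_{300}$. Put*
$$P=\sum_{a\in\mathcal A^+}\int_{J_{200}}|\Phi\circ S_a-\Phi|,\qquad A=\omega(J_{200}).$$
*Then $\omega(J_2)\le CP+o(1)A$.*

For a map $g$, we write $\beta_g(I)=\int_I|\Phi\circ g-\Phi|$.

**Lemma 5.2.** *Let $\frac12\le g'\le2$ on an interval $I$, and let $V=\operatorname{Var}(\log g';I)\le1$.*

(i) *$\omega(gI)\le C(\omega(I)+\beta_g(I))$.*

*Let $D_0$ be the interval between $x$ and $g(x)\neq x$, and suppose that $D_j=g^jD_0\subset I$ for $0\le j\le n$.*

(ii) *If $|D_n|\le C\min_j|D_j|$, then $\omega(D_n)\le C\,\omega(D_0)|D_n|/|D_0|+C\beta_g(I)$.*

(iii) *If all $|D_j|$ are comparable, then $\omega(D_0\cup\dots\cup D_n)\le C(1+nV)\omega(D_0)+Cn\beta_g(I)$.*

*Proof.* Part (i) follows from substitution and (2.1). For the other parts, normalize $\Phi$ to have mean zero on $D_0$. The $D_j$ do not overlap, so $\operatorname{Var}(\log(g^j)';D_0)\le V$. For an interval $D\subset D_0$, telescoping gives
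$$\int_{g^jD}\Phi=\int_D\Phi\,(g^j)'+O\Big(\frac{|D_j|}{\min_i|D_i|}\,\beta_g(I)\Big).$$
By (2.1), the integral on the right is $O(\omega(D_0)|D_j|/|D_0|)$. For $D=D_0$ this bound improves by a factor $V$. Both assertions follow. ∎

*Proof of Theorem 5.1.* We may assume that $A>0$ and that $|\int_I\Phi|\le A$ for all $I\subset J_{200}$.

**Step 1: the scale.** Choose $\epsilon_0\in(0,\eta)$ with $\epsilon_0^{1/2}\sup|\Phi|\le A$. Let $\epsilon(t)$ be the maximum of $\epsilon_0$ and the infimum of the precisions of charts on $J_t$. This function is nondecreasing and $O(\eta)$.

Starting at $t=100$, replace $t$ by $t+3\epsilon(t)^{1/20}$ as long as this more than doubles $\epsilon(t)$. The process stops, and the increments sum to $O(\eta^{1/20})$. We obtain $t\in[100,101]$ such that
$$\epsilon(t+3h)\le2\epsilon,\qquad\text{where }\epsilon=\epsilon(t),\ h=\epsilon^{1/20}.$$

Apply Lemma 4.2 to a chart $\xi$ of precision $3\epsilon$ on $J_{t+3h}$. From now on lengths, derivatives, $\omega$ and $\beta$ refer to the coordinate $u$. By (2.1), this changes $\omega$ by at most a constant factor. Put
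$$N=\epsilon^{-1/10^5},\qquad\Lambda=\epsilon^{1/15}\le N^{-6600},\qquad r_0=N^2\epsilon,\qquad\bar\omega(r)=\int_{-6}^6\omega([u,u+r])\,du.$$

**Step 2: words.** A *word* $w$ of length $l$ is a composition of $l$ maps $S_a^{\pm1}$, $a\in\mathcal A^+$. Its *shift* $\tau$ is the corresponding sum of the numbers $\pm\rho_a$, and its *displacement* is $d_w=u\circ w-u$. If $l\le N^{50}$ and all intermediate images of $I$ lie in $J_{t+2h}$, then on $I$
$$\begin{gathered}\xi\circ w-\xi=\tau+O(l\epsilon),\qquad d_w=\tau+O(l\Lambda),\qquad w'=1+O(l\Lambda),\\ \operatorname{Var}(\log w';I)\le Cl(|I|+\Lambda),\qquad\beta_w(I)\le ClP.\end{gathered}\tag{5.1}$$
A word is *central* if all its partial shifts lie in $[-20,20]$. For central words, (5.1) holds on $J_{20}$.

We define random central words $w_j$ with shifts $\tau_j\in[0,1)$. Let $w_0$ be the identity. With probability $\frac12$, put $w_{j+1}=w_j$. Otherwise choose $a\in\mathcal A^+$ and a sign uniformly, and put $w_{j+1}=(S_1^{-k}S_a)^{\pm1}w_j$, with $k$ determined by $\tau_{j+1}\in[0,1)$.

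By Lemma 4.2(i), the $k$th Fourier coefficient of the law of $\tau_j$ is at most $\exp(-cj|k|^{-2\delta})$ in modulus. The Erdős–Turán inequality (Kuipers and Niederreiter, 1974) gives
$$\big|\mathbb P(\tau_j\in I)-|I|\big|\le C(j+1)^{-1/(3\delta)}\qquad\text{for all intervals }I\subset[0,1).\tag{5.2}$$
For $j=n:=\lfloor N\rfloor$ this is less than $\epsilon$. In particular, every number in $[-15,15]$ is within $\epsilon$ of the shift of a central word of length $O(N)$.

The aim of Steps 3 to 5 is the estimate
$$\bar\omega(r_0)\le CN^{-10}(P+A).\tag{5.3}$$
It is immediate if $\epsilon=\epsilon_0$. So in these steps we assume that no chart on $J_t$ has precision less than $\epsilon$.

**Step 3: the commutators are not too small.** Define $d_{ab}=u\circ S_aS_b-u\circ S_bS_a$ at those $y$ for which $y,S_aS_by,S_bS_ay\in J_{t+h}$. Put $\kappa=\max_{a,b}\sup|d_{ab}|$. Then $\kappa\le C\epsilon$.

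Let $v$ be affine in $u$ on $[0,S_10]$ and satisfy $v\circ S_1=v+1$. Then $v'=1+O(\Lambda)$. The functions $e_a=v\circ S_a-v$ satisfy $e_a'=O(\Lambda)$ and $e_a\circ S_1-e_a=O(\kappa)$.

Put $\tilde\xi=\mathbb E[v\circ w_n]$. Commuting $S_a$ through $w_n$, and using (5.1) and (5.2), we obtain on $J_{10}$
$$\tilde\xi(S_ay)-\tilde\xi(y)=\mathbb E\,e_a(w_ny)+O(N\kappa)=\int_0^1e_a\big(\xi^{-1}(\xi(y)+\tau)\big)\,d\tau+O(N\kappa+N\Lambda\epsilon).$$
By the approximate periodicity of $e_a$, the integral is constant up to $O(\kappa+\Lambda\epsilon)$. For $a=1$ it equals $1$.

Normalize $\tilde\xi$ affinely so that it maps $[0,S_10]$ onto $[0,1]$, and extend it from there by $\tilde\xi\circ S_1=\tilde\xi+1$. Commuting $S_a$ with $S_1$ a bounded number of times shows that this is a chart on $J_t$ of precision $O(N\kappa+N\Lambda\epsilon)$. It satisfies $\tilde\xi'=1+O(N\Lambda)$. Since its precision is at least $\epsilon$,
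$$\kappa\ge N^{-2}\epsilon.\tag{5.4}$$

Let $g_1$ be a central word of length $O(N)$ whose shift is within $\epsilon$ of $N^{20}\epsilon$. The chart $\xi$ shows that its displacement $d_1$ is comparable to $N^{20}\epsilon$. In the chart $\tilde\xi$, its displacement is constant up to $O(N^2\epsilon)$. Therefore
$$d_1=\nu\,(1+O(N^{-18}))\quad\text{on }J_{10},\qquad\text{with a constant }\nu\asymp N^{20}\epsilon.\tag{5.5}$$

**Step 4: a word with nonconstant displacement.** Consider words of length $O(N^2)$ and shift at most $\epsilon$ in modulus, on intervals $I\subset J_5$ whose intermediate images stay within $\epsilon^{1/2}$ of $J_{t+h}$. We claim that for one such word $g_2$, the displacement $d_2$ has oscillation at least $N^{-6}\epsilon$ on $I$.

Suppose not. Apply this to the conjugates of $(S_bS_a)^{-1}S_aS_b$ by powers of $S_1$. It follows that each $d_{ab}$ is within $O(N^{-6}\epsilon)$ of a constant $\kappa_{ab}=-\kappa_{ba}$ on its whole domain.

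Fix $b\ne1$. Take $\lfloor N^2\rfloor$ letters $S_b$, interspersed with letters $S_1^{-1}$ to keep the partial shifts bounded. Append $O(N)$ letters to make the shift at most $\epsilon$ in modulus. Call this central word $w$. Commuting $S_a$ through $w$ gives
$$u(S_aw0)-u(wS_a0)=N^2(\kappa_{ab}-\rho_b\kappa_{a1})+O(N\kappa+N^{-4}\epsilon).$$
The left side is $d_w(0)-d_w(S_a0)+O(N^2\Lambda\epsilon)=O(N^{-6}\epsilon)$. By (5.4), we get $\kappa_{ab}-\rho_b\kappa_{a1}=O(\kappa/N)$.

Taking $a=1$ gives $\kappa_{1b}=O(\kappa/N)$. Then all $\kappa_{ab}$ are $O(\kappa/N)$, which contradicts the definition of $\kappa$. This proves the claim.

**Step 5: proof of (5.3).** We have $d_2=O(N^2\epsilon)$. By (5.5), the ratio $\psi=d_2/d_1$ is $O(N^{-18})$, and its range on $I$ has length at least $N^{-27}$.

Put $Q=N^{40}$. The middle third of this range contains at least $N^{52}$ fractions $p/q$ with $q\in[Q,2Q]$ prime and $0<|p|<q$. They are $(2Q)^{-2}$-separated. For each of them, choose an interval $I_{p/q}\subset I$ on which $\psi$ passes between the values $p/q+Q^{-2}/10$ and $p/q$, attaining them at the endpoints and staying between them.

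Since $\psi'=O(N^2\Lambda/\nu)$, the $N^{61}\epsilon$-neighbourhoods $I_{p/q}^+$ of these intervals are disjoint. So we can fix $p/q$ with
$$|I^+_{p/q}|\le CN^{-52},\qquad(\beta_{g_1}+\beta_{g_2})(I^+_{p/q})\le CN^{-50}P.$$

Let $g$ be $g_2^qg_1^{-p}$ or its inverse. This word has $O(Q)$ factors $g_i^{\pm1}$, and their successive images of $I_{p/q}$ stay in $I_{p/q}^+$. Hence, on $I_{p/q}$,
$$\begin{gathered}\pm d_g=q\,d_1(\psi-p/q)+O(N^{102}\Lambda\epsilon),\qquad d_g'=O(N^{42}\Lambda),\\ \beta_g(I_{p/q})\le CN^{-10}P,\qquad\operatorname{Var}(\log g';I_{p/q})\le CN^{-10}.\end{gathered}$$
Thus $|d_g|\asymp N^{-20}\epsilon$ at one endpoint, and $|d_g|\le N^{-100}\epsilon$ at the other. Choose between the word and its inverse so that $g$ moves the first endpoint into the interval. Let $D_0,D_1,\dots$ be the intervals between the successive iterates of this endpoint, up to the first point where $|d_g|=N^{-30}\epsilon$.

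On the last stretch of length $N^{1000}\epsilon$ we have $|d_g|\le2N^{-30}\epsilon$. Lemma 5.2(ii) gives $\omega(D_j)\le CN^{-10}(P+A)$ for each $D_j$ in this stretch.

For $|kr_0|\le15$, choose central words $w^{(k)}$ of length $O(N)$ with shifts within $\epsilon$ of $kr_0$. The measure $\bar\beta=r_0\sum_k\beta_{w^{(k)}}$ has mass $O(NP)$ on $J_{10}$.

The last stretch contains $N^{990}$ nonoverlapping blocks of consecutive $D_j$, each of length between $100r_0$ and $200r_0$. One block $J^\circ$ satisfies $\beta_g(J^\circ)+\bar\beta(J^\circ)\le N^{-900}P$. It consists of $O(N^{32})$ intervals, and $\operatorname{Var}(\log g';J^\circ)=O(N^{42}\Lambda)$. By Lemma 5.2(iii),
$$\omega(J^\circ)\le CN^{-10}(P+A).$$

By the first estimate in (5.1), each interval $[u,u+r_0]$ with $|u|\le6$ lies in some $w^{(k)}J^\circ$. Each $k$ serves a set of $u$ of measure $O(r_0)$. Lemma 5.2(i) now gives $\bar\omega(r_0)\le C(\omega(J^\circ)+\bar\beta(J^\circ))$, which proves (5.3).

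**Step 6: longer intervals.** Let $r_0\le r\le N^{-14}$. Let $g$ be a central word of length $O(N)$ with shift within $\epsilon$ of $r/10$. Its displacement lies between $r/30$ and $r$. Lemma 5.2(iii) applies with $O(N)$ intervals and $V=O(N^2r+N\Lambda)$, and yields
$$\omega([u,u+Nr])\le C\omega([u,u+r])+CN\beta_g([u,u+2Nr]).$$
Integration gives $\bar\omega(Nr)\le C\bar\omega(r)+CN^3rP$. Fewer than $10^5$ iterations, starting from (5.3), lead to
$$\bar\omega(r_1)\le CN^{-10}(P+A),\qquad r_1=N^{-13}.\tag{5.6}$$

**Step 7: conclusion.** Let $I\subset[-3,3]$ be an interval. Consider one of the finitely many moves $f=S_1^{-k}S_a$ of the random walk, with shift $s=\rho_a-k$. Put $T=[0,1)\cap[-s,1-s)$. The move $f$ is available when $\tau_j\in T$, and $f^{-1}$ when $\tau_j\in T+s$. They are chosen with the same probability.

Together they contribute to $\mathbb E\int_I(\Phi\circ w_{j+1}-\Phi\circ w_j)$ a fixed multiple of
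$$\int(\Phi\circ f-\Phi)(F_j^+-F_j^-),$$
where
$$F_j^+=\mathbb E\big[\mathbf 1_{\{\tau_j\in T\}}\mathbf 1_{w_jI}\,(w_j^{-1})'\big],\qquad F_j^-=\mathbb E\big[\mathbf 1_{\{\tau_j\in T+s\}}\mathbf 1_{f^{-1}w_jI}\,(w_j^{-1}f)'\big].$$
By (5.1) and (5.2), both $F_j^+(x)$ and $F_j^-(x)$ equal $|T\cap(x-I)|+O((j+1)^{-2}+N\Lambda)$. The main terms cancel, and the errors have a bounded sum over $j<n$. Hence
$$\int_I\Phi=\int\Phi F+O(P),\qquad F=\mathbb E\big[\mathbf 1_{w_nI}\,(w_n^{-1})'\big].$$

Put $F_0(x)=|[0,1]\cap(x-I)|$. Again by (5.1) and (5.2), $|F-F_0|\le CN\Lambda$. Moreover, $\operatorname{Var}(F-F_0;J)\le CNr_1$ on every interval $J$ of length $r_1/2$.

Partition $[-5,5]$ into such intervals, up to one remainder outside the supports of $F$ and $F_0$. On each of them, split $\Phi$ into its mean, which is $O(A/r_1)$, and a function of mean zero. Integration by parts and (5.6) give
$$\Big|\int\Phi\,(F-F_0)\Big|\le CN\Lambda A/r_1+CN\bar\omega(r_1)\le CN^{-9}(P+A).$$

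Finally, let $G$ be the primitive of $\Phi$ with $G(0)=0$. By substitution,
$$\int\Phi F_0=\int_I\big(G(x+1)-G(x)\big)\,dx=\int_I\big(G(S_1x)-G(x)\big)\,dx+O(\Lambda A).$$
The derivative of $G\circ S_1-G$ is $(\Phi\circ S_1-\Phi)S_1'+\Phi\,(S_1'-1)$. Both the supremum and the variation of $S_1'-1$ are $o(1)$, because $S_1$ is concave in $y$ and $\|u-\mathrm{id}\|_{C^2}=o(1)$. By (2.1), $G\circ S_1-G$ is therefore within $CP+o(1)A$ of a constant $c_0$.

We have shown that $|\int_I(\Phi-c_0)|\le CP+o(1)A$ for all $I\subset[-3,3]$. Returning to the coordinate $y$ by (2.1) completes the proof. ∎

### 5.2 Application to convex bodies

**Corollary 5.3.** *If $\eta$ is sufficiently small, every ghost of a flat convex body vanishes almost everywhere.*

*Proof.* Lemmas 3.1 and 3.2 and Theorem 5.1 give
$$\omega(J_{300})\le C\omega(J_2)\le CP+o(1)\,\omega(J_{300})\le o(1)\,\omega(J_{300}).$$
So $\omega(J_{300})=0$. By Lemma 3.1, the continuous nonnegative functions $\sigma_1$ and $\sigma_{-1}$ vanish on $J_{200}$. Lemma 3.3 applies. ∎

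*Proof of Theorem 1.1.* Fix $\eta$ as in Corollary 5.3, and let $s=\min\{\eta/4,1/4000\}$. Let $U$ consist of the directions of the vectors $(1,sa)$ and $(sa,1)$, $a\in\mathcal A$.

The X-rays in the coordinate directions confine $\phi$ to the bounding rectangle of $K$. After exchanging the coordinates if necessary, the height $b$ of this rectangle is at least its width. Let $y_0$ be its middle height, and let the chord of $K$ at this height have left endpoint $(x_0,y_0)$ and length $w\le b$. By convexity, both sides of $K$ satisfy $|dx/dy|\le4$ for $|y-y_0|\le b/4$. The map
$$(x,y)\mapsto\Big(\frac{x-x_0}{w},\ \frac{y-y_0}{sw}\Big)$$
therefore takes $K$ to a flat body, and it takes the direction $(1,sa)$ to $(1,a)$. It turns $\mathbf 1_K-\phi$ into a ghost, which vanishes by Corollary 5.3.

In $\mathbb R^d$, apply this to almost every plane parallel to the span of $U$. If the section of $K$ by such a plane has area zero, then $\phi$ vanishes almost everywhere on that plane. ∎

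## 6. Least squares estimators based on moments

Let $\mathcal D$ be the set of measurable functions $[0,1]^2\to[0,1]$. For $u\in U$ and $k\ge0$, the number
$$\mu_{uk}(\phi)=2^{-k}\int\phi(x)\langle x,u^\perp\rangle^k\,dx$$
is a moment of $X_u\phi$. Here $u^\perp$ denotes a unit vector orthogonal to $u$.

**Theorem 6.1.** *For every $\varepsilon>0$ there are $k_0\in\mathbb N$ and $\gamma>0$ with the following property. If $K\subset[0,1]^2$ is a convex body, $\phi\in\mathcal D$, and $|\mu_{uk}(\phi)-\mu_{uk}(\mathbf 1_K)|\le\gamma$ for all $u\in U$ and $k\le k_0$, then $\|\phi-\mathbf 1_K\|_1\le\varepsilon$.*

*Proof.* Otherwise there are counterexamples $K_j,\phi_j$ with $k_0=j$ and $\gamma=1/j$. Along a subsequence, $\mathbf 1_{K_j}\to\mathbf 1_K$ in $L^1$ for a compact convex set $K$, and $\phi_j\to\phi\in\mathcal D$ weakly.

The X-rays of $\phi$ and $\mathbf 1_K$ have compact support and equal moments, so they coincide. Hence $\phi=\mathbf 1_K$, by Theorem 1.1, or trivially if $K$ has area zero. Then
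$$\|\phi_j-\mathbf 1_{K_j}\|_1=\int\big(\phi_j+\mathbf 1_{K_j}-2\phi_j\mathbf 1_{K_j}\big)\to0,$$
a contradiction. ∎

Suppose that the moments $\mu_{uk}(\mathbf 1_K)$, $u\in U$, $k\le N$, are measured with an error vector $e$. Let $\hat\phi$ be a least squares fit among the functions in $\mathcal D$ that are constant on the cells of the $n\times n$ grid. This is a convex quadratic program, and it involves no constraint on the shape.

**Corollary 6.2.** *If $n,N\to\infty$ and $\|e\|_2\to0$, then $\|\hat\phi-\mathbf 1_K\|_1\to0$, uniformly over all convex bodies $K\subset[0,1]^2$.*

*Proof.* The cell averages of $\mathbf 1_K$ are within $O(1/n)$ of $\mathbf 1_K$ in $L^1$, and $|\mu_{uk}(f)|\le2^{-k/2}\|f\|_1$. So the moment vectors of $\hat\phi$ and $\mathbf 1_K$ differ by at most $C/n+2\|e\|_2$. Theorem 6.1 applies. ∎
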